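\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\RP}{\mathbf{RP}^1}
\newcommand{\PSL}{PSL(2,\mathbf{R})}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\pt}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Invariant Operators and $(m+2)\,m!$ Schwarzian Cocycles
on Differential Forms of the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $m$, the $m$-linear differential operators on one-forms that
commute with $\Diff(S^1)$ are classified: they span a space of dimension
$m!$. The first differentiable cohomology of $\Diff(S^1)$ relative to
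$\PSL$, with coefficients in $m$-linear operators on one-forms, has total
dimension $(m+2)\,m!$. As consequences, we prove the conjectures of Wood and
of Hivert and Thi\'ery on the rational Steenrod algebra, and we decompose
Demailly's invariant jet differentials of unbounded order into irreducible
$GL(n)$-modules.
\end{abstract}

\section{Introduction}

\noindent{\bf 1.1.}
Let $\alpha_i=\phi_i(x)\,dx$, $i=1,\dots,m$, be one-forms on the circle
$\RP\cong S^1$. The product and the Wronskian,
$$
\phi_1\cdots\phi_m\,(dx)^m
\qquad\hbox{and}\qquad
\det\bigl(\phi_i^{(j-1)}\bigr)\,(dx)^{m(m+1)/2},
$$
keep their form under every change of the parameter $x$. Most differential
expressions do not. The best known correction term is the Schwarzian
derivative
$$
S(f)=\frac{f'''}{f'}-\frac32\left(\frac{f''}{f'}\right)^2,
$$
which appears when the parameter is changed in a Sturm--Liouville operator.
It is a 1-cocycle on the diffeomorphism group, and it vanishes on the
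M\"obius subgroup $\PSL$.

These examples lead to two questions about the differential operators with
$m$ arguments.

\medskip\noindent
(a) Which of them are invariant under all diffeomorphisms? This is Veblen's
problem, see \cite{Ki}.

\medskip\noindent
(b) Which 1-cocycles with values in such operators vanish on $\PSL$? These
are the analogues of the Schwarzian derivative.

\pt{1.2.}
For tensor densities of arbitrary weights, the answers are known when $m$ is
small. Question (a) was settled for $m=2$ by Grozman \cite{Gr} and for $m=3$
by Bouarroudj \cite{B2}. Question (b) was settled for $m=1$ by Bouarroudj and
Ovsienko \cite{BO}, who found three families of cocycles and two isolated
ones; for the Lie algebra see \cite{FF1}, and for higher dimensions
\cite{LO}. The Lie algebra version for $m=2$ is treated in \cite{B1}.

For arbitrary $m$, the closest results are those of Feigin and Fuchs. They
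classified the skew-symmetric invariant operators \cite{FF2}. They also found
a basis of a product of $m$ tensor modules with generic parameters
(\cite{FF1}, see also \cite{FKK}), which bounds the number of invariant
operators by $m!$ for generic weights.

For one-forms, question (a) has also arisen, in other terms, in two other
subjects.

\medskip\noindent
(c) Wood \cite{Wo} conjectured that the quotient of the ideal
$(x_1\cdots x_m)\subset\mathbf Q[x_1,\dots,x_m]$ by the action of the
rational Steenrod algebra is the graded regular representation of the
symmetric group. Hivert and Thi\'ery \cite{HT} extended the conjecture to a
one-parameter family. Partial results are in \cite{HT,BGW,DM}. To our
knowledge, both conjectures have remained open.

\medskip\noindent
(d) Demailly \cite{De} introduced the algebra of differential polynomials of
a curve that are invariant under reparametrization. It has been computed for
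small orders and dimensions \cite{De,Ro,Me}.

\pt{1.3.}
We answer (a) and (b) for any number of arguments, when the arguments are
one-forms or functions. Applications to (c) and (d) are given in Section 7.
Densities of other weights are not classified here; the Appendix shows that
the answer for them is different.

The proof uses a property special to weight one. A product of $m$ one-forms
is a form of top degree in $m$ variables, and on such forms the Lie
derivative satisfies $L_{hv}=L_v\circ h$ for every function $h$. This allows
us to replace the infinite-dimensional Lie algebra of vector fields by a free
module of rank $m$ over the ring of polynomials.

\section{The modules of multilinear differential operators}

In what follows, $\Diff(\RP)$ is the group of smooth orientation-preserving
diffeomorphisms, and $x$ is an affine parameter.

\pt{2.1.}
Let $\cF_\nu$, $\nu\in\mathbf R$, be the space of densities
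$\phi(x)(dx)^\nu$, with the right action
$f^*\phi=(\phi\circ f)\,(f')^\nu$. Thus $\cF_0$ consists of functions and
$\cF_1$ of one-forms. Denote by $\cD^m_\nu$ the space of $m$-linear
differential operators $\cF_1\times\dots\times\cF_1\to\cF_\nu$:
\begin{equation}\label{op}
A(\alpha_1,\dots,\alpha_m)=
\sum_a c_a(x)\,\phi_1^{(a_1)}\cdots\phi_m^{(a_m)}\,(dx)^\nu .
\end{equation}
The order of $A$ is the largest $|a|=a_1+\dots+a_m$ that occurs.
Diffeomorphisms act by
$$
(f^*A)(f^*\alpha_1,\dots,f^*\alpha_m)=f^*\bigl(A(\alpha_1,\dots,\alpha_m)\bigr),
$$
and the symmetric group $S_m$ permutes the arguments. The module
$\cD^{p,m}_\nu$ is defined in the same way, with $p$ functions and $m$
one-forms as arguments.

\pt{2.2.}
Let $\cD$ be one of these modules. A 1-cocycle is a map
$c:\Diff(\RP)\to\cD$ such that
$$
c(f\circ g)=g^*c(f)+c(g).
$$
It is {\it differentiable} if, for some $N$, all the operators $c(f)$ have
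order at most $N$, and their coefficients at $x$ are smooth functions of the
$N$-jet of $f$ at $x$. We write
$$
H^0(\cD)\qquad\hbox{and}\qquad
H^1(\cD)=H^1_{\rm diff}(\Diff(\RP),\PSL;\cD).
$$
The first is the space of invariant operators. The second is the space of
differentiable cocycles vanishing on $\PSL$, modulo the coboundaries
$f\mapsto f^*A-A$ of the $\PSL$-invariant operators $A$.

\section{The main result}

\noindent{\bf 3.1.}
Put
$$
[m]!=\prod_{k=1}^m(1+t+\dots+t^{k-1}),\qquad
\Sigma_m=\{a\in\mathbf Z^m:\ 0\le a_i\le m-i\}.
$$
Then $[m]!=\sum_{a\in\Sigma_m}t^{|a|}$. Let $R_m=\bigoplus_dR_m^d$ be the
quotient of the ring of polynomials in $m$ variables by the ideal generated
by the symmetric polynomials without constant term. It is classical that
$R_m$ is the regular representation of $S_m$, with Hilbert series $[m]!$.

\begin{theorem}\label{main}
Let $m\ge1$. The spaces $H^0(\cD^m_\nu)$ and $H^1(\cD^m_\nu)$ vanish unless
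$d=\nu-m$ is a non-negative integer. In that case:

\smallskip\noindent
{\rm(i)} An invariant operator \eqref{op} has constant coefficients and is
homogeneous of order $d$. Its coefficients $c_a$ with $a\in\Sigma_m$,
$|a|=d$, can be prescribed arbitrarily, and they determine the operator.
Hence
$$
\sum_d\dim H^0(\cD^m_{m+d})\,t^d=[m]!\,.
$$

\noindent
{\rm(ii)} The classes of cocycles are counted by
$$
\sum_d\dim H^1(\cD^m_{m+d})\,t^d=(t^{m+1}+t^{m+2}+\dots+t^{2m+2})\,[m]!\,.
$$

\noindent
{\rm(iii)} There are isomorphisms of $S_m$-modules
$$
H^0(\cD^m_{m+d})\cong R_m^d,\qquad
H^1(\cD^m_{m+d})\cong\bigoplus_{j=m+1}^{2m+2}R_m^{d-j}.
$$
\end{theorem}

In particular, the order of an invariant operator is at most $m(m-1)/2$, and
only the multiples of the Wronskian reach this order.

Denote the series in (i) and (ii) by $I_m(t)$ and $C_m(t)$, and put $I_0=1$,
$C_0=t^2$.

\begin{corollary}
For $p$ functions and $m$ one-forms, the spaces $H^0(\cD^{p,m}_\nu)$ and
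$H^1(\cD^{p,m}_\nu)$ vanish unless $d=\nu-m$ is a non-negative integer. The
generating series of their dimensions are, respectively,
$$
\sum_{k=0}^p\binom pk\,t^k\,I_{m+k}(t)
\qquad\hbox{and}\qquad
\sum_{k=0}^p\binom pk\,t^k\,C_{m+k}(t).
$$
\end{corollary}

\noindent{\bf Examples.}
For a single one-form, $C_1=t^2+t^3+t^4$. These are the three cocycles of
\cite{BO}. For a single function we get $t^2+t^3+t^4+t^5$, and the last term
is the isolated cocycle of \cite{BO} with values in the operators
$\cF_0\to\cF_5$. For two functions, the invariant operators are counted by
$1+2t+t^2+t^3$, in agreement with \cite{Gr}.

\pt{3.2.}
Theorem \ref{main} comes from a statement on Lie algebra homology. Let $\kk$
be a field of characteristic zero. Put $e_j=z^{j+1}\,d/dz$, and let $L_k$ be
the Lie algebra spanned by the $e_j$ with $j\ge k$. For
$\mu=(\mu_1,\dots,\mu_m)\in\kk^m$, put
$$
\cO=\kk[z_1,\dots,z_m],\qquad
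\omega=\prod_{i=1}^m z_i^{\mu_i-1}dz_i,\qquad T_\mu=\cO\,\omega .
$$
We grade $T_\mu$ by the degree of the polynomial factor. The algebra $L_0$
acts on it by Lie derivatives in all the variables at once:
\begin{equation}\label{act}
e_j(z^a\omega)=\sum_{i=1}^m(a_i+\mu_i+j)\,z_i^j\,z^a\omega .
\end{equation}
We call $\mu$ {\it non-resonant} if
$$
\sum_{i\in I}\mu_i+b\ne0\qquad
\hbox{for all non-empty $I\subset\{1,\dots,m\}$ and all integers $b\ge|I|$}.
$$
Ordinary one-forms correspond to $\mu=(1,\dots,1)$, which is non-resonant.

\begin{theorem}\label{alg}
Let $\mu$ be non-resonant.

\smallskip\noindent
{\rm(i)} The classes of $z^a\omega$, $a\in\Sigma_m$, form a basis of
$H_0(L_1;T_\mu)=T_\mu/L_1T_\mu$.

\smallskip\noindent
{\rm(ii)} The Hilbert series of $H_1(L_1;T_\mu)$ is
$(t^{m+1}+\dots+t^{2m+2})\,[m]!$.

\smallskip\noindent
{\rm(iii)} If all the $\mu_i$ are equal, then, as graded $S_m$-modules,
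$H_0(L_1;T_\mu)\cong R_m$, and $H_1(L_1;T_\mu)$ is the sum of the copies of
$R_m$ shifted by $m+1,\dots,2m+2$.
\end{theorem}

Here $S_m$ permutes the variables in the polynomial factor. We deduce Theorem
\ref{main} and its corollary in Section 4, and prove Theorem \ref{alg} in
Sections 5 and 6.

\section{Reduction to the Lie algebra of vector fields}

\noindent{\bf 4.1.}
Take $\kk=\mathbf R$ and $T=T_{(1,\dots,1)}$, with homogeneous components
$T^d$. The value of an operator \eqref{op} at $x=0$ is a linear functional on
the Taylor expansions of its arguments, namely
$z^a\omega\mapsto a_1!\cdots a_m!\,c_a(0)$. These values fill the space
$V=\bigoplus_d(T^d)^*$, on which the stabilizer of $0$ acts. Infinitesimally,
$L_1$ acts by the representation dual to \eqref{act}, and $e_0$ acts on
$(T^d)^*$ by the scalar $\nu-m-d$.

\begin{lemma}\label{red}
One has $H^0(\cD^m_\nu)=V^{L_0}$. The space $H^1(\cD^m_\nu)$ is the space of
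Lie algebra cocycles $\gamma:L_0\to V$ with $\gamma(e_0)=\gamma(e_1)=0$,
modulo the coboundaries of the vectors annihilated by $e_0$ and $e_1$.
\end{lemma}

\noindent{\bf Proof.}
Let $G_N$ be the group of $N$-jets of orientation-preserving diffeomorphisms
fixing $0$. It is connected and simply connected, with Lie algebra $L_0/L_N$.
Let $B$ be the stabilizer of $0$ in $\PSL$. It is connected, with Lie algebra
spanned by $e_0,e_1$.

Since $\PSL$ is transitive, evaluation at $0$ identifies the $\PSL$-invariant
operators with $V^B$, and the $\Diff(\RP)$-invariant operators with
$V^{L_0}$.

A cocycle $c$ vanishing on $\PSL$ satisfies
$c(h_1\circ f\circ h_2)=h_2^*c(f)$ for $h_1,h_2\in\PSL$. It is therefore
determined by the values $\Gamma(f)=c(f)(0)$ for $f(0)=0$. If $c$ is
differentiable, then $\Gamma$ is a smooth cocycle on some $G_N$, vanishing on
$B$, with values in a finite-dimensional submodule of $V$. Conversely, given
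such a $\Gamma$, choose $h_x\in\PSL$ with $h_x(0)=x$ and put
$$
c(f)(x)=(h_x^{-1})^*\,\Gamma\bigl(h_{f(x)}^{-1}\circ f\circ h_x\bigr).
$$
Since $\Gamma$ vanishes on $B$, this does not depend on the choices. It is a
differentiable cocycle vanishing on $\PSL$.

Smooth cocycles of $G_N$ in a finite-dimensional module correspond
bijectively to cocycles of its Lie algebra. It remains to see that every
$\gamma$ as in the lemma arises from some $G_N$. The condition
$\gamma(e_0)=0$ gives $e_0\gamma(e_j)=j\gamma(e_j)$, that is,
\begin{equation}\label{hom}
\gamma(e_j)\in(T^{d-j})^*,\qquad d=\nu-m .
\end{equation}
So $\gamma$ has finite-dimensional range and vanishes on $L_N$ for $N>d$.
\qed

\pt{4.2. Proof of Theorem \ref{main}.}
By Lemma \ref{red} and \eqref{hom}, both spaces vanish unless $d$ is a
non-negative integer. For such $d$, the space $V^{L_0}$ is dual to the
component of degree $d$ of $T/L_1T$. An invariant operator commutes with
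translations, so its coefficients are constant. Thus (i) follows from Theorem
\ref{alg}(i).

A cocycle on $L_0$ vanishing on $e_0$ is the same thing as a cocycle on $L_1$
satisfying \eqref{hom}. The operator $e_1$ is injective on $T$, as one sees
from the term of highest degree in $z_1$. Hence
$e_1:(T^d)^*\to(T^{d-1})^*$ is onto, and every cocycle on $L_1$ satisfying
\eqref{hom} is cohomologous to one that vanishes on $e_1$. Two such
representatives differ by the coboundary of a vector of $(T^d)^*$ annihilated
by $e_1$. Therefore $H^1(\cD^m_{m+d})$ is dual to the component of degree $d$
of $H_1(L_1;T)$.

These identifications commute with $S_m$, whose representations are
self-dual. So (ii) and (iii) follow from Theorem \ref{alg}. \qed

\pt{4.3. Proof of the Corollary.}
Lemma \ref{red} holds, with the same proof, when some arguments are
functions. As an $L_0$-module,
$\mathbf R[z]=\mathbf R\oplus z\mathbf R[z]$, and the differential identifies
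the second summand with $\mathbf R[z]\,dz$, lowering the degree by one. So
the module of Taylor expansions is a direct sum over the subsets of the $p$
functions. A subset with $k$ elements contributes the module for $m+k$
one-forms, shifted in degree by $k$.

If $m+k\ge1$, we apply 4.2. If $m+k=0$, the summand is the trivial module. It
has one invariant, in degree $0$. Since $[L_1,L_1]=L_3$, it has one cocycle
vanishing on $e_1$, in degree $2$; this is the Schwarzian derivative. \qed

\section{Vector fields tangent to the diagonals}

This section contains the main step of the proof. From now on $\mu$ is
non-resonant and $T=T_\mu$.

\pt{5.1.}
Put
$$
\partial_i=\frac{\partial}{\partial z_i},\qquad
\theta_j=\sum_{i=1}^m z_i^{j+1}\partial_i,\qquad
\sigma=z_1\cdots z_m,\qquad
P(s)=\prod_{i=1}^m(s-z_i).
$$
Let $\Theta$ be the $\cO$-module spanned by the $\theta_j$ with $j\ge1$, and
let $\Theta_0=\Theta+\cO\theta_0$. These are modules of logarithmic vector
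fields in the sense of Saito \cite{Sa}. Both are closed under the commutator,
since $[\theta_i,\theta_j]=(j-i)\theta_{i+j}$.

The relations $P(z_i)=0$ express $\theta_{j+m}$ through
$\theta_j,\dots,\theta_{j+m-1}$. By the Vandermonde determinant, $\Theta$ is
therefore free with basis $\theta_1,\dots,\theta_m$, and $\Theta_0$ is free
with basis $\theta_0,\dots,\theta_{m-1}$. For $j=0$, the coefficient of
$\theta_0$ in this relation is $P(0)=\pm\sigma$. Hence
\begin{equation}\label{euler}
\sigma\,\theta_0\in\Theta .
\end{equation}

A vector field $v=\sum v_i\partial_i\in\Theta_0$ acts on $T$ by the Lie
derivative of forms of top degree:
\begin{equation}\label{lie}
L_v(h\omega)=\sum_{i=1}^m
\Bigl(\partial_i(v_ih)+(\mu_i-1)\frac{v_ih}{z_i}\Bigr)\omega .
\end{equation}
In particular, $e_j$ acts as $L_{\theta_j}$. For $h\in\cO$ and $y\in T$ one
has
\begin{equation}\label{rules}
L_{hv}\,y=L_v(hy)=v(h)\,y+h\,L_vy,\qquad [L_v,L_w]=L_{[v,w]} .
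\end{equation}

By a {\it $\Theta$-module} we mean an $\cO$-module $M$ with operators $L_v$,
linear in $v\in\Theta$ over $\kk$, that satisfy \eqref{rules}. Its homology
$H_p(\Theta;M)$ is that of the complex
$C_p(\Theta;M)=M\otimes_\cO\Lambda^p_\cO\Theta$ (see \cite{Ri}), with
\begin{align*}
\delta(y\otimes v_1\wedge\dots\wedge v_p)
={}&\sum_i(-1)^iL_{v_i}y\otimes
v_1\wedge\cdots\widehat{v_i}\cdots\wedge v_p\\
&+\sum_{i<j}(-1)^{i+j}y\otimes[v_i,v_j]\wedge
v_1\wedge\cdots\widehat{v_i}\cdots\widehat{v_j}\cdots\wedge v_p .
\end{align*}
The rules \eqref{rules} make $\delta$ well defined on the tensor product over
$\cO$. Since $\Theta$ is free, short exact sequences of modules give long
exact sequences in homology. The same definitions apply to $\Theta_0$.

We give $\theta_j$ the degree $j$. Then $\delta$ preserves the degree. If $M$
is a graded $\Theta$-module with Hilbert series $M(t)$, the Euler
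characteristic of the complex is
\begin{equation}\label{chi}
M(t)\prod_{j=1}^m(1-t^j).
\end{equation}

\pt{5.2.}
A polynomial $g$ is {\it admissible} if it is a product of linear forms $z_i$
and $z_i-z_j$, $i\ne j$. Repetitions and the empty product are allowed. Each
$\theta_j$, $j\ge0$, maps each of these linear forms to a multiple of itself.
So $gT$ is a $\Theta_0$-submodule of $T$.

\begin{proposition}\label{key}
Let $g$ be admissible and $M=gT$. Then $H_p(\Theta;M)=0$ for $p>0$, and the
classes of $gz^a\omega$, $a\in\Sigma_m$, form a basis of $H_0(\Theta;M)$.
\end{proposition}

We argue by induction on $m$, for all $g$ and all non-resonant $\mu$ at once.
For $m=0$ there is nothing to prove. The first step moves the problem to the
coordinate hyperplanes.

\begin{lemma}\label{homotopy}
The map $H_p(\Theta;M)\to H_p(\Theta;M/\sigma M)$ is injective for all $p$,
and bijective for $p=0$.
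\end{lemma}

\noindent{\bf Proof.}
The module $M$ is torsion-free, so $C(\Theta;M)$ is a subcomplex of
$C(\Theta_0;M)$. On the latter, define
$$
\varepsilon(y\otimes v_1\wedge\dots\wedge v_p)
=y\otimes\theta_0\wedge v_1\wedge\dots\wedge v_p .
$$
By Cartan's formula, $-(\delta\varepsilon+\varepsilon\delta)$ is the action of
the Euler field $\theta_0$. On chains of degree $b$, this is multiplication
by $\mu_1+\dots+\mu_m+b$.

Let $c$ be a non-zero homogeneous cycle in $C(\Theta;\sigma M)$. Its degree
$b$ is at least $m$, so $\mu_1+\dots+\mu_m+b\ne0$. By \eqref{euler},
$\varepsilon(c)$ lies in $C(\Theta;M)$. Hence $c$ is a boundary in
$C(\Theta;M)$. The map $H_p(\Theta;\sigma M)\to H_p(\Theta;M)$ is therefore
zero, and the long exact sequence gives the result. \qed

\pt{5.3.}
Following the idea of Feigin and Fuchs \cite{FF1}, we filter $M$ by the
submodules
$$
M_k=z_1\cdots z_k\,M,\qquad M_0=M,\quad M_m=\sigma M .
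$$
Put $N_k=M_{k-1}/M_k$ for $1\le k\le m$.

\begin{lemma}\label{hyper}
One has $H_p(\Theta;N_k)=0$ for $p\ge2$. The space $H_0(\Theta;N_k)$ is
spanned by the classes of $gz^a\omega$, where $a\in\Sigma_m$ has its first
zero entry in the $k$-th place.
\end{lemma}

\noindent{\bf Proof.}
A prime will denote the objects of 5.1 built from the $m-1$ variables $z_i$,
$i\ne k$, and the corresponding parameters $\mu_i$. These parameters are
again non-resonant.

(1) Write $z_1\cdots z_{k-1}\,g=z_k^r\,g_1$, where $z_k$ does not divide
$g_1$. Up to sign, $g'=g_1|_{z_k=0}$ is admissible. Put $M'=g'T'$. The map
$$
h\,z_k^r\,\omega\ \longmapsto\ h|_{z_k=0}\;\omega'\qquad(h\in g_1\cO)
$$
identifies $N_k$ with $M'$.

A field $v\in\Theta$ is tangent to the hyperplane $z_k=0$, and it restricts
to a field $v'\in\Theta'$. Since $z_k^2$ divides $v_k$, the summand $i=k$ in
formula \eqref{lie} for $L_v(hz_k^r\omega)$ is divisible by $z_k^{r+1}$. So
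our identification takes $L_v$ to $L_{v'}$. We obtain a surjective map of
complexes
\begin{equation}\label{restr}
C(\Theta;N_k)\longrightarrow C(\Theta';M').
\end{equation}

(2) To find its kernel, put
$$
\eta=\sum_{i=1}^m z_i^2\,P'(z_i)\,\partial_i
=z_k^2\prod_{i\ne k}(z_k-z_i)\;\partial_k ,
$$
where, by our convention, $P'(s)=\prod_{i\ne k}(s-z_i)$. The first expression
shows that $\theta_1,\dots,\theta_{m-1},\eta$ is a basis of $\Theta$. The
second shows that $\eta$ restricts to zero on the hyperplane. Thus $\eta$
acts on $N_k$ by zero, and the kernel of \eqref{restr} consists of the chains
divisible by $\eta$.

For $j\ge1$ we have
$$
[\theta_j,\eta]=\Bigl((1-j)z_k^j+
\sum_{i\ne k}\frac{z_k^{j+1}-z_i^{j+1}}{z_k-z_i}\Bigr)\eta .
$$
Modulo $z_k$, the coefficient of $\eta$ is
$\sum_{i\ne k}z_i^j=\theta_j'(\sigma')/\sigma'$. It follows from the formula
for $\delta$ that
$$
y\otimes\eta\wedge v_1\wedge\dots\wedge v_{p-1}\ \longmapsto\
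\sigma'y\otimes v_1'\wedge\dots\wedge v_{p-1}'
$$
identifies the kernel with $C_{p-1}(\Theta';\sigma'M')$, up to the sign of
the differential. So there is an exact sequence of complexes
$$
0\to C_{\bullet-1}(\Theta';\sigma'M')\to C_\bullet(\Theta;N_k)
\to C_\bullet(\Theta';M')\to0 .
$$

(3) The induction hypothesis applies to both $M'$ and $\sigma'M'$. Hence
$H_p(\Theta;N_k)=0$ for $p\ge2$, and $H_0(\Theta;N_k)=H_0(\Theta';M')$. The
basis vectors $g'z^{a'}\omega'$, $a'\in\Sigma_{m-1}$, of the last space lift
to $g\,z_1\cdots z_{k-1}\,z^{a'}\omega$. The exponents $a$ of the monomials
$z_1\cdots z_{k-1}z^{a'}$ are exactly those with
$$
1\le a_i\le m-i\ \ (i<k),\qquad a_k=0,\qquad 0\le a_i\le m-i\ \ (i>k).
$$
This is the set described in the lemma. \qed

\pt{5.4. Proof of Proposition \ref{key}.}
The module $M/\sigma M$ has a filtration with quotients $N_1,\dots,N_m$. By
Lemmas \ref{homotopy} and \ref{hyper}, we get $H_p(\Theta;M)=0$ for $p\ge2$,
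and $H_0(\Theta;M)$ is spanned by the classes of $gz^a\omega$,
$a\in\Sigma_m$.

Let $H_0(t)$ and $H_1(t)$ be the Hilbert series of the two remaining homology
spaces. The spanning set gives $H_0(t)\le t^{\deg g}\,[m]!$, coefficient by
coefficient. On the other hand, \eqref{chi} gives
$$
H_0(t)-H_1(t)=\frac{t^{\deg g}}{(1-t)^m}\prod_{j=1}^m(1-t^j)
=t^{\deg g}\,[m]!\,.
$$
Hence $H_1(t)=0$, and the spanning set is a basis. \qed

\section{The homology of $L_1$}

In this section we prove Theorem \ref{alg}.

\pt{6.1. Degree zero.}
By \eqref{rules}, $L_{h\theta_j}y=e_j(hy)$. So the operators $L_v$,
$v\in\Theta$, and the operators $e_j$, $j\ge1$, have the same total image in
$T$. Therefore
$$
H_0(L_1;T)=H_0(\Theta;T),
$$
and part (i) is Proposition \ref{key} for $g=1$.

\pt{6.2. Degree one.}
Write the elements of $L_1$ as $X(s)\partial_s$, and let
$\theta_X=\sum_iX(z_i)\partial_i$. Consider
$$
A=\cO\otimes L_1=s^2\cO[s]\,\partial_s,
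$$
with the bracket
$$
[hX,h_1Y]=hh_1[X,Y]+h\,\theta_X(h_1)\,Y-h_1\theta_Y(h)\,X
\qquad(X,Y\in L_1,\ h,h_1\in\cO).
$$
The map $hX\mapsto h\theta_X$ is a surjective homomorphism $A\to\Theta$, and
through it $A$ acts on $T$. The complex $C(A;T)$, defined as in 5.1, is the
standard complex $T\otimes\Lambda^\bullet L_1$ of the Lie algebra $L_1$.

The kernel of $A\to\Theta$ consists of the fields vanishing at
$s=z_1,\dots,z_m$:
$$
K=u\,\cO[s]\,\partial_s,\qquad u=s^2P(s).
$$
(Families of Lie algebras of this kind were considered by Feigin and Retakh
\cite{FR}.) On $K$ the bracket is $\cO$-bilinear, and
$$
[uF\partial_s,uG\partial_s]=u^2(F\,\partial_sG-G\,\partial_sF)\,\partial_s .
$$
Taking $F=1$, we see that $[K,K]=u^2\cO[s]\partial_s$. Thus
$$
Q=K/[K,K]
$$
is a free $\cO$-module with basis $s^ju\,\partial_s$, $0\le j\le m+1$. These
vectors are $S_m$-invariant, and their degrees are $m+1,\dots,2m+2$. The
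formula $L_v(y\otimes Y)=L_vy\otimes Y+y\otimes[v,Y]$, where $v$ is lifted to
$A$, makes $T\otimes_\cO Q$ a $\Theta$-module.

\begin{lemma}\label{five}
One has $H_1(L_1;T)\cong H_0(\Theta;T\otimes_\cO Q)$.
\end{lemma}

\noindent{\bf Proof.}
Let $Z_\bullet$ be the kernel of $C(A;T)\to C(\Theta;T)$. It is spanned by
the chains with at least one factor in $K$. So $Z_0=0$ and
$Z_1=T\otimes_\cO K$. Since $K$ acts on $T$ by zero,
$$
\delta(y\otimes Y\wedge v)=L_vy\otimes Y+y\otimes[v,Y]
\qquad(Y\in K,\ v\in A).
$$
The elements with $v\in K$ span $T\otimes[K,K]$. Hence
$H_1(Z)=H_0(\Theta;T\otimes_\cO Q)$. In the exact sequence
$$
H_2(\Theta;T)\to H_1(Z)\to H_1(L_1;T)\to H_1(\Theta;T),
$$
the outer terms vanish by Proposition \ref{key}. \qed

\begin{lemma}\label{filt}
The $\Theta$-module $T\otimes_\cO Q$ has a finite filtration whose quotients
are isomorphic to modules $gT$ with $g$ admissible.
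\end{lemma}

\noindent{\bf Proof.}
Let $(r_0,r_1,r_2,\dots,r_{m+1})=(0,0,z_1,\dots,z_m)$. Define $u_0=u$ and
$u_{j+1}=(s-r_j)u_j$, so that $u_{m+2}=u^2$. For $X\in L_1$,
\begin{equation}\label{gen}
[X,u_j\partial_s]=
\Bigl(\sum_r\frac{X(s)-X(r)}{s-r}-\frac{dX}{ds}(s)\Bigr)u_j\,\partial_s ,
\end{equation}
where $r$ runs over the roots of $u_j$, with multiplicities. So the modules
$u_j\cO[s]\partial_s$ are stable under $A$, and they define a filtration of
$Q$. The $j$-th quotient is free of rank one over $\cO$. The field $X$
multiplies its generator by the value of the parenthesis in \eqref{gen} at
$s=r_j$.

For $j=0,1$, we set $s=0$. Since $X$ vanishes to second order at $0$, the
value is
$$
\sum_i\frac{X(z_i)}{z_i}=\frac{\theta_X(\sigma)}{\sigma}.
$$
For $j=i+1$ with $1\le i\le m$, we set $s=z_i$. This is a simple root of
$u_j$, and its contribution cancels the last term in the parenthesis. The
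other roots give $\theta_X(g_i)/g_i$, where
$$
g_i=z_i^4\prod_{l<i}(z_i-z_l)^2\prod_{l>i}(z_i-z_l).
$$
After tensoring with $T$, the quotients are therefore
$\sigma T,\ \sigma T,\ g_1T,\dots,g_mT$. \qed

\pt{6.3. End of the proof.}
By Lemma \ref{filt} and Proposition \ref{key}, the module $T\otimes_\cO Q$
has no $\Theta$-homology in positive degrees. So the Hilbert series of its
$H_0$ is the Euler characteristic \eqref{chi}, which equals
$$
\frac{t^{m+1}+\dots+t^{2m+2}}{(1-t)^m}\prod_{j=1}^m(1-t^j).
$$
With Lemma \ref{five}, this proves (ii).

Suppose that the $\mu_i$ are equal. Then $S_m$ acts on $C(\Theta;T)$ and on
$C(\Theta;T\otimes_\cO Q)$, fixing the bases of $\Theta$ and $Q$. We may
therefore take the Euler characteristics in the representation ring of $S_m$.
The ring $\cO$ is free over the symmetric polynomials, whose generators have
degrees $1,\dots,m$. Hence the graded character of $\cO$, multiplied by
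$\prod_{j=1}^m(1-t^j)$, is that of $R_m$. This proves (iii), and completes
the proof of Theorem \ref{alg}. \qed

\section{Relations to the Steenrod algebra and to jet differentials}

\noindent{\bf 7.1.}
Hivert and Thi\'ery \cite{HT} deform the power sums into the operators
$$
P_j=\sum_{i=1}^m x_i^j\Bigl(1+q\,x_i\frac{\partial}{\partial x_i}\Bigr),
\qquad j\ge1 .
$$
They conjecture that the quotient of the polynomial ring by the images of the
$P_j$ is the graded regular representation, if $q$ is a formal parameter or a
complex number not of the form $-a/b$ with $1\le a\le m$ and
$b\in\mathbf N$.

For $q=1$, multiplication by $x_1\cdots x_m$ turns $P_j$ into the operator
$\sum_ix_i^{j+1}\partial/\partial x_i$ on the ideal $(x_1\cdots x_m)$. These
operators generate the rational Steenrod algebra, and this case is Wood's
conjecture \cite{Wo}.

\begin{theorem}\label{wood}
Let $q\in\kk$ be different from all the numbers $-a/b$, where $a,b$ are
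integers with $1\le a\le m$ and $b\ge a$. Then the monomials with exponents
in $\Sigma_m$ form a basis of
$$
\kk[x_1,\dots,x_m]\Big/\sum_{j\ge1}P_j\,\kk[x_1,\dots,x_m],
$$
and this quotient is isomorphic to $R_m$ as a graded $S_m$-module. In
particular, the conjectures of Wood and of Hivert and Thi\'ery hold.
\end{theorem}

\noindent{\bf Proof.}
For $q=0$ the quotient is $R_m$, and the basis is Artin's. Let $q\ne0$ and
put $\mu_i=1/q$ for all $i$. The hypothesis says precisely that $\mu$ is
non-resonant. The linear map
$$
x^a\ \longmapsto\ \prod_{i=1}^m(a_i+1/q)\;z^a\omega
$$
is $S_m$-equivariant, and it is bijective because no factor vanishes. By
\eqref{act}, it takes $P_j$ to $q\,e_j$. Now apply Theorem \ref{alg}. A formal
parameter is covered by $\kk=\mathbf C(q)$. \qed

\pt{7.2.}
Let $f=(f_1,\dots,f_n)$ be a germ of a holomorphic curve in $\mathbf C^n$.
Demailly's space $E_{k,w}$ of invariant jet differentials \cite{De} consists
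of the polynomials $F$ in $f',\dots,f^{(k)}$ such that
$$
F(f\circ\varphi)=(\varphi')^w\,F(f)\circ\varphi
$$
for every reparametrization $\varphi$. It does not depend on $k$ once
$k\ge w$; call this stable space $E_w$. It is a representation of $GL(U)$,
where $U$ is the $n$-dimensional space spanned by the coordinates $f_i$.

For a standard Young tableau $\tau$, let $|\tau|$ be its number of boxes and
$\mathbf S_\tau$ the Schur functor of its shape. Its major index
$\mathrm{maj}(\tau)$ is the sum of the $i$ such that $i+1$ lies in a lower
row than $i$.

\begin{theorem}\label{jets}
For all $n$ and $w$,
$$
E_w\ \cong\bigoplus_{|\tau|+\mathrm{maj}(\tau)=w}\mathbf S_\tau(U),
$$
where $\tau$ runs over the standard Young tableaux. The polynomials of degree
$m$ in $\bigoplus_wE_w$ form a $GL(U)$-module isomorphic to $U^{\otimes m}$,
of dimension $n^m$.
\end{theorem}

\noindent{\bf Proof.}
The $df_i$ are one-forms. Take $\kk=\mathbf C$ and $T=T_{(1,\dots,1)}$. By
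polarization, the polynomials of degree $m$ and weight $m+d$ in the
derivatives of $f$ form the space $(U^{\otimes m}\otimes(T^d)^*)^{S_m}$. Such
a polynomial is invariant if and only if $L_1$ annihilates it. By Theorem
\ref{alg}(iii), the invariant ones form the $GL(U)$-module
$(U^{\otimes m}\otimes R_m^d)^{S_m}$.

Summing over $d$ gives $U^{\otimes m}$, since $R_m$ is the regular
representation. By the formula of Lusztig and Stanley \cite{St}, the
multiplicity in $R_m^d$ of an irreducible $S_m$-module is the number of
standard tableaux of its shape with major index $d$. Schur--Weyl duality now
gives the decomposition. \qed

\medskip\noindent{\bf Remark.}
The count $n^m$ also occurs for differentially homogeneous polynomials. There
it is the Schmidt--Kolchin conjecture, proved by Etesse \cite{Et}, and
corresponds to $q=0$ in 7.1. Theorem \ref{jets} does not describe the
subspaces $E_{k,w}\subset E_w$ for small $k$.

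\section{Appendix}

One might expect the series $[m]!$ to count the invariant operators for
generic weights as well. It does not: the series $[4]!$ ends with $t^6$, and
we have the following.

\begin{proposition}
For $(\lambda_1,\dots,\lambda_4)$ in a non-empty Zariski open set, there is
no invariant operator of order $6$ on
$\cF_{\lambda_1}\times\dots\times\cF_{\lambda_4}$ with values in densities.
\end{proposition}

\noindent{\bf Proof.}
As in 4.1, such an operator is a non-zero functional on the polynomials of
degree $6$ in $\cO=\mathbf R[z_1,\dots,z_4]$ that vanishes on $L_1\cO$. Now
$X\in L_1$ acts by
$\sum_i\bigl(X(z_i)\partial_i+\lambda_i\frac{dX}{ds}(z_i)\bigr)$. So $L_1\cO$
consists of the polynomials
$$
\rho(F)=\sum_{i=1}^4\bigl(\partial_iF+\lambda_i\,\partial_sF\bigr)\big|_{s=z_i},
\qquad F\in s^2\cO[s].
$$
The condition that they fill the component of degree $6$ is Zariski open. It
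suffices to satisfy it for one $\lambda$.

Put $w_i=z_i\prod_{j<i}(z_i-z_j)$ and $J=(w_1,\dots,w_4)$. Let $\lambda_4$
and the ratios $\lambda_i/\lambda_{i+1}$ tend to infinity. For $h\in\cO$,
$$
\frac1{\lambda_i}\,
\rho\Bigl(h\int_0^s y\prod_{j<i}(y-z_j)\,dy\Bigr)\ \longrightarrow\ h\,w_i .
$$
The quotient $\cO/J$ has the basis $z^a$, $a_i<i$. Its component of degree
$6$ is spanned by $z_2z_3^2z_4^3$.

For $F=z_2\int_0^syP(y)\,dy$, the polynomial $\rho(F)$ does not depend on
$\lambda$. Modulo $J$ we have $z_1=z_2^2=z_2z_3^3=0$ and
$z_2z_4^4=z_2z_3z_4^3$. Only the summand $i=4$ of $\rho(F)$ survives, and
$$
\rho(F)\equiv-z_2\int_0^{z_4}y^3(y-z_3)\,dy
\equiv\frac1{20}\,z_2z_3^2z_4^3 .
$$
So $\rho(F)$ and finitely many of the limits $hw_i$ span the component of
degree $6$. Spanning is an open condition, and it therefore holds for
$\lambda$ far enough along our limit. \qed

\end{document}
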